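\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{ques}[thm]{Question}
\newtheorem{rems}[thm]{Remarks}

\newcommand{\cO}{{\mathcal O}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\mld}{\operatorname{mld}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title{Invariance of plurigenera for singular fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
All irreducible fibers of a flat, projective morphism between smooth varieties have the same plurigenera, however singular or nonreduced they are. With no assumption on the fibers, the direct images of the relative pluricanonical sheaves are locally free, and the relative minimal and canonical models are flat.
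\end{abstract}

\maketitle

By a theorem of Siu, the plurigenera $h^0(X_s,\omega_{X_s}^m)$ are constant in a smooth, projective family \cite{siu98, siu02}. The same holds if the fibers have canonical singularities \cite{kaw99, tak07}. The proofs extend pluricanonical forms from a special fiber to the total space, and they use that this fiber is only mildly singular.

For $m=1$, Koll\'ar and Kov\'acs discovered that the hypothesis can be moved from the fiber to the total space. If $X\to S$ is flat and projective and $X$ has rational singularities, then the $h^i(X_s,\omega_{X_s})$ are constant, even across nonreduced fibers \cite[Thm.~1]{kk}.

We treat the same problem for all $m$. Two things change: rational singularities are no longer enough, and reducible fibers can be exceptions. However, if the total space is smooth, then Siu's theorem holds for every irreducible fiber. Varieties are quasi-projective over $\CC$, and $s$ always denotes a closed point.

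\begin{thm}\label{main}
Let $g:X\to S$ be a flat, projective morphism from a smooth variety, $L$ a $g$-semiample line bundle, and $m\geq 1$. Consider the restriction maps
$$
\alpha_s: g_*\bigl(\omega_{X/S}^m\otimes L\bigr)\otimes k(s)\to
H^0\bigl(X_s,\omega_{X_s}^m\otimes L\bigr).
$$
\begin{enumerate}
\item The sheaf $g_*\bigl(\omega_{X/S}^m\otimes L\bigr)$ is locally free.
\item $\alpha_s$ is injective for every $s$.
\item $\alpha_s$ is bijective if $X_s$ is irreducible, or if none of its irreducible components is uniruled.
\end{enumerate}
In particular, $h^0(X_s,\omega_{X_s}^m)$ has the same value for all fibers as in (\ref{main}.3).
\end{thm}

\begin{rems}
Here $S$ is smooth and the fibers are local complete intersections, so $\omega_{X_s}$ is a line bundle. Irreducibility refers to the underlying space of $X_s$. The plurigenera are those of the scheme $X_s$, not of a resolution.

Part (\ref{main}.1) is automatic if $\dim S\leq 2$, since the sheaf is reflexive. It was known for smooth morphisms by Siu's theorem, and for $m=1$, $L=\cO_X$ by \cite{kk}. Fujino proved local freeness of $g_*\omega^m_{X/S}$ for weakly semistable morphisms whose general fiber has a good minimal model \cite{fuj}. I am not aware of an earlier statement of (\ref{main}.3) for $m\geq 2$, even when $S$ is a curve.

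The plurigenera can jump at a reducible fiber (Example~\ref{ex.red}), and at an integral fiber if $X$ is singular (Example~\ref{ex.jump}). The latter example also answers \cite[Question~14]{kk}. Local freeness can fail if $X$ is Gorenstein and terminal (Example~\ref{ex.flip}). Theorem~\ref{sing} gives conditions on the singularities of $X$ under which the conclusions still hold.

The proof uses two results from recent preprints. One is Landi's solution of Shokurov's conjecture that minimal log discrepancies are at most the dimension (Theorem~\ref{landi}). The other is the existence of good minimal models (Theorem~\ref{gmm}). Only older cases of the second are needed if the general fiber is of general type, or has dimension $\leq 3$, or if $L$ is $g$-ample.

The plan of deducing invariance of plurigenera from the minimal model program goes back to Nakayama \cite{nak}; see also \cite[Sec.~12]{km92} and \cite{fuj}. In those works the singularities of the fibers control what the program does to the fibers. The new point here is that this control can come from the total space alone.
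\end{rems}

To make this precise, let $g:X\to S$ be projective and $L$ a $g$-semiample $\QQ$-divisor. Let $X\dashrightarrow Y$ be a finite sequence of flips and divisorial contractions of a $(K_X+L)$-MMP over $S$, with structure map $h:Y\to S$. Write $U\subset X$ for the open set on which all the steps are isomorphisms. We identify $U$ with its image in $Y$, and set $U_s:=U\cap X_s$.

\begin{thm}\label{fibers}
With the above notation, assume that $X$ is smooth.
\begin{enumerate}
\item If $Y_s\not\subset U$, then $\dim (Y_s\setminus U)<\dim (X_s\setminus U)$.
\item If $g$ is flat, then so is $h$, and $U_s$ is dense in $Y_s$ for every $s$.
\item If $g$ is flat and $X_s$ is as in (\ref{main}.3), then $U_s$ is dense in $X_s$, and $Y_s\setminus U$ has codimension $\geq 2$ in $Y_s$.
\end{enumerate}
\end{thm}

For instance, an Abelian fibration that has a flat model with smooth total space also has a flat, relatively minimal model over the same base. For birational $g$, we get that the fibers of the canonical modification of a singularity have no larger dimension than those of any projective resolution. Shokurov studied relations between log discrepancies and the dimensions of exceptional loci in \cite{sho}.

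Theorems~\ref{fibers} and \ref{main} are proved in Paragraphs~\ref{fibers.pf} and \ref{main.pf}. Before that we note three consequences.

\begin{cor}\label{cor.lin}
Let $P$ be a smooth, projective variety and $|D|$ a basepoint-free linear system on it. Then all irreducible members of $|D|$ have the same plurigenera.
\end{cor}

\begin{proof}
The incidence variety in $P\times |D|$ is smooth over $P$ and flat over $|D|$, so we can use (\ref{main}.3).
\end{proof}

The canonical ring of a singular variety need not be finitely generated, even for surfaces with normal crossings \cite{kol11}. This does not happen for our fibers.

\begin{cor}\label{cor.can}
Let $g:X\to S$ be as in Theorem~\ref{main}. Then the relative canonical model $\Proj_S\bigoplus_m g_*\omega_{X/S}^m$ is flat over $S$. If $X_s$ is irreducible, then the ring $\bigoplus_m H^0(X_s,\omega_{X_s}^m)$ is finitely generated, and its $\Proj$ is the fiber of the relative canonical model over $s$.
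\end{cor}

\begin{proof}
The algebra $\bigoplus_m g_*\omega_{X/S}^m$ is finitely generated by \cite{bchm}. Apply Theorem~\ref{main} in degrees $m\geq 1$, and \cite[Thm.~1]{kk} in degree $0$.
\end{proof}

\begin{cor}\label{cor.cm}
Let $g:X\to S$ be a surjective, projective, equidimensional morphism from a smooth variety. Then each $g_*\omega_X^m$, $m\geq 1$, is zero or maximal CM.
\end{cor}

\begin{proof}
We argue as in \cite[Cor.~5]{kk}. Take $S$ affine, with a Noether normalization $\pi:S\to\Aff^d$. Then $\pi\circ g$ is flat, so $\pi_*g_*\omega_X^m$ is locally free by (\ref{main}.1).
\end{proof}

\subsection*{The proof of Theorem~\ref{main}}{\ }
\medskip

We write $A_{X,\Delta}(E)$ for the log discrepancy of a divisor $E$ over a pair $(X,\Delta)$, and $A_X(E)$ if $\Delta=0$. If $X$ is smooth at the generic point of the center of $E$, then $A_X(E)$ is at least the codimension of this center. We need the following bound in the opposite direction.

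\begin{thm}[Landi \cite{landi}]\label{landi}
Let $Y$ be a klt variety and $T\subsetneq Y$ an irreducible closed subset. Then there is a divisor $E$ over $Y$ with center $T$ such that $A_Y(E)\leq\codim_YT$.
\end{thm}

For a closed point this is the inequality $\mld(y,Y)\leq\dim Y$. The general case follows, since $\mld(y,Y)=\mld(\eta_T,Y)+\dim T$ for general $y\in T$ \cite[Sec.~2]{amb}.

\begin{thm}\label{gmm}
Let $(X,\Delta)$ be a $\QQ$-factorial klt pair, projective over $S$. Then a finite sequence of $(K_X+\Delta)$-flips and divisorial contractions over $S$ leads to a pair $(Y,\Delta_Y)$ such that
\begin{enumerate}
\item either $K_Y+\Delta_Y$ is semiample over $S$,
\item or there is a Mori fiber space $\psi:Y\to B$ over $S$. In particular, $\dim B<\dim Y$ and $-(K_Y+\Delta_Y)$ is $\psi$-ample.
\end{enumerate}
\end{thm}

This is in \cite{bchm} if $\Delta$ or $K_X+\Delta$ is big over $S$, or if $K_X+\Delta$ is not pseudo-effective over $S$. In the remaining cases a good minimal model exists by \cite{oai, hjl}, and then an MMP with scaling terminates by \cite[2.9]{hx}. By \cite[2.12]{hx}, it is enough to have a good minimal model for the very general fiber.

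The last ingredient is a twisted form of \cite[Thm.~1]{kk}, proved in Paragraph~\ref{twist.pf}.

\begin{prop}\label{twist}
Let $(Y,\Gamma)$ be a klt pair and $h:Y\to S$ a flat, projective morphism to a smooth variety. Let $M$ be a Weil divisor such that $M\sim_{\QQ}K_Y+\Gamma$. Then the sheaves $R^ih_*\cO_Y(M)$ are locally free and commute with base change.
\end{prop}

Theorem~\ref{landi} enters through the next lemma.

\begin{lem}\label{key}
Let $X\dashrightarrow Y$ and $U$ be as before Theorem~\ref{fibers}, with $X$ $\QQ$-factorial and klt. Then $Y$ is $\QQ$-factorial and klt. For every irreducible closed subset $T\subset Y_s\setminus U$ there is a divisor $E$ over $X$, whose center on $X$ lies in $X_s\setminus U$, such that
$$
A_X(E)<\codim_YT.
$$
\end{lem}

\begin{proof}
After adding the pull-back of an ample divisor on $S$, we may assume that $|rL|$ is basepoint-free for some $r\geq 2$. Take a general $D\in|rL|$ and set $\Delta:=\frac1rD$. Then $(X,\Delta)$ is klt and $X\dashrightarrow Y$ is a sequence of steps of its MMP, whichever $D$ we took. So $Y$ is $\QQ$-factorial and $(Y,\Delta_Y)$ is klt, hence $Y$ is klt.

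Theorem~\ref{landi} gives a divisor $E$ with center $T$ such that $A_Y(E)\leq \codim_YT$. Its center on $X$ lies over $s$ and is disjoint from $U$. Now choose $D$ so that it does not contain this center. Then
$$
A_X(E)=A_{X,\Delta}(E)<A_{Y,\Delta_Y}(E)\leq A_Y(E)\leq\codim_YT.
$$
The strict inequality holds by \cite[3.38]{km}: no step decreases log discrepancies, and at least one step is not an isomorphism at the generic point of the center of $E$.
\end{proof}

\begin{say}[Proof of Theorem~\ref{fibers}]\label{fibers.pf}
Let $T$ be an irreducible component of $Y_s\setminus U$, and take $E$ as in Lemma~\ref{key}. Since $X$ is smooth,
$$
\codim_X(X_s\setminus U)\leq A_X(E)<\codim_YT.
$$
This proves (\ref{fibers}.1).

Assume that $g$ is flat of relative dimension $n$. Every irreducible component of $Y_s$ has dimension $\geq n$, while $\dim(Y_s\setminus U)<n$. Thus $U_s$ is dense in $Y_s$, and $Y_s$ has pure dimension $n$. As $Y$ is CM and $S$ is smooth, $h$ is flat. This proves (\ref{fibers}.2).

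For (\ref{fibers}.3) it is enough to show that $U_s$ is dense in $X_s$, since then (\ref{fibers}.1) gives $\dim(Y_s\setminus U)\leq n-2$. By (\ref{fibers}.2), $U_s$ is not empty. This settles the case when $X_s$ is irreducible.

Otherwise, suppose that an irreducible component $Z\subset X_s$ is disjoint from $U$. Consider the first step that is not an isomorphism at the generic point of $Z$, and let $\tau:X_i\to V_i$ be its extremal contraction. The birational transform $Z_i\subset X_i$ of $Z$ is an irreducible component of $(X_i)_s$, and it lies in the exceptional locus of $\tau$. The fibers of $\tau$ are rationally chain connected \cite{hm}. So a general point of $Z_i$ lies on a rational curve contracted by $\tau$. This curve is contained in $(X_i)_s$, hence in $Z_i$. Thus $Z$ is uniruled, contrary to our assumption. \qed
\end{say}

\begin{say}[Proof of Theorem~\ref{main}]\label{main.pf}
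We may assume that $S$ is affine and $\omega_S\cong\cO_S$. Let $n$ be the relative dimension, view $L$ as a Cartier divisor, and set $N:=mK_X+L$. As in Lemma~\ref{key}, there is a klt pair $(X,\Delta)$ with $\Delta\sim_{\QQ}\frac1mL$. Let $X\dashrightarrow Y$ be given by Theorem~\ref{gmm}. Let $N_Y\sim_{\QQ}m(K_Y+\Delta_Y)$ be the push-forward of $N$, and set $F:=\cO_Y(N_Y)$.

By (\ref{fibers}.2), $h:Y\to S$ is flat. The sheaf $F$ is CM by \cite[5.25]{km}. Therefore $F_s:=F\otimes\cO_{Y_s}$ is a CM sheaf with support $Y_s$.

On a common resolution of $X$ and $Y$, the pull-back of $N$ is the sum of the pull-back of $N_Y$ and of an effective divisor that is exceptional over $Y$. Hence
$$
\mathcal E:=g_*\cO_X(N)=h_*F,
$$
as subsheaves of the constant sheaf of rational functions. Restricting sections, we get a commutative diagram
$$
\begin{array}{ccc}
\mathcal E\otimes k(s) & \stackrel{\beta_s}{\longrightarrow} & H^0(Y_s,F_s)\\[1ex]
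{\scriptstyle\alpha_s}\downarrow\phantom{\scriptstyle\alpha_s} && \phantom{\scriptstyle\rho_Y}\downarrow{\scriptstyle\rho_Y}\\[1ex]
H^0\bigl(X_s,\cO_X(N)|_{X_s}\bigr) & \stackrel{\rho_X}{\longrightarrow} & H^0(U_s,F_s).
\end{array}
\eqno{(\ref{main.pf}.1)}
$$

\medskip
\noindent{\it Claim \ref{main.pf}.2.} $\mathcal E$ is locally free and $\beta_s$ is bijective.
\medskip

Let us grant this for the moment; it contains (\ref{main}.1). Since $U_s$ is dense in $Y_s$ and $F_s$ has no embedded points, $\rho_Y$ is injective. So $\rho_X\circ\alpha_s=\rho_Y\circ\beta_s$ is injective, which gives (\ref{main}.2).

Now let $X_s$ be as in (\ref{main}.3). By (\ref{fibers}.3), the complement of $U_s$ in $Y_s$ has codimension $\geq 2$. Since $F_s$ is CM, $\rho_Y$ is bijective, hence so is $\rho_X\circ\alpha_s$. Also by (\ref{fibers}.3), $U_s$ is dense in $X_s$. Since $\cO_X(N)|_{X_s}$ has no embedded points, $\rho_X$ is injective. Therefore $\alpha_s$ is bijective.

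It remains to prove the Claim. In case (\ref{gmm}.1), the divisor $(m-1)(K_Y+\Delta_Y)$ is semiample. Adding a general member of its $\QQ$-linear system to $\Delta_Y$, we get a klt pair $(Y,\Gamma)$ such that $N_Y\sim_{\QQ}K_Y+\Gamma$. Then Proposition~\ref{twist} gives the Claim.

In case (\ref{gmm}.2), $-N_Y$ is $\psi$-ample, so $\mathcal E=0$. We need to show that $H^0(Y_s,F_s)=0$. As $Y_s$ may be nonreduced, we do this by duality. Set $G:=\cO_Y(K_Y-N_Y)$ and $G_s:=G\otimes\cO_{Y_s}$. The scheme $Y_s$ is cut out by a regular sequence, so multiplication gives a pairing
$$
F_s\otimes G_s\to\omega_Y\otimes\cO_{Y_s}\cong\omega_{Y_s}.
$$
It is perfect at the generic points of $Y_s$, since these lie in $U$ and $Y$ is smooth there. We thus have an injection
$$
H^0(Y_s,F_s)\hookrightarrow\Hom(G_s,\omega_{Y_s})\cong H^n(Y_s,G_s)^*.
\eqno{(\ref{main.pf}.3)}
$$
By Kawamata--Viehweg vanishing, $R^i\psi_*G=0$ for $i>0$. All fibers of $\psi$ have positive dimension, so the fibers of $p:B\to S$ have dimension $<n$. Hence
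$$
R^nh_*G=R^np_*(\psi_*G)=0.
$$
Top cohomology commutes with base change, so $H^n(Y_s,G_s)=0$. Now (\ref{main.pf}.3) completes the proof. \qed
\end{say}

\subsection*{Examples}{\ }
\medskip

The first example shows why (\ref{main}.3) needs a hypothesis on the components.

\begin{exmp}\label{ex.red}
Let $C$ be a smooth, projective curve of genus $\geq 2$, and $X$ the blow-up of $C\times\Aff^1$ at a point $(c,0)$. Then $X_0=C\cup\PP^1$, and $\omega_{X_0}$ restricts to $\omega_C(c)$ and to $\cO_{\PP^1}(-1)$. So for $m\geq 2$,
$$
h^0(X_0,\omega_{X_0}^m)=h^0\bigl(C,\omega_C^m((m-1)c)\bigr)=h^0(C,\omega_C^m)+m-1.
$$
\end{exmp}

Next we give a degeneration of smooth surfaces to an integral surface with hypersurface singularities, in which all plurigenera jump. Thus (\ref{main}.3) does depend on the smoothness of $X$. The number $h^1(X_t,\cO_{X_t})$ jumps as well, which answers \cite[Question~14]{kk} affirmatively.

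\begin{exmp}\label{ex.jump}
Fix $a\geq 2$. On $\PP^1_{u:v}\times\Aff^1_t$, let $V$ be the cokernel of
$$
(u^a,v^a,0,-t):\cO(-a)\to\cO^3\oplus\cO(-a).
$$
It is locally free of rank $3$ with trivial determinant, and
$$
V_t\cong\cO^3\quad\mbox{for } t\neq 0,\qquad V_0\cong\cO(a)\oplus\cO\oplus\cO(-a).
$$
Let $x,y,z$ be the sections of $V$ coming from $\cO^3$. Let $C=(q=0)\subset\PP^2$ be a general quartic curve, and set
$$
X:=\bigl(q(x,y,z)=0\bigr)\subset\PP(V).
$$
Then $p:X\to\PP^1\times\Aff^1$ is a flat family of plane quartics, and $X_t\cong C\times\PP^1$ for $t\neq 0$.

The fiber of $X_0$ over $(u{:}v)$ is the cone over $C\cap(u^ax+v^ay=0)$. These intersections form the cyclic cover $(u/v)^a=-y/x$ of $C$, which is integral since $y/x$ has a simple zero. So $X_0$ is irreducible and generically reduced. Being CM, it is integral.

By adjunction, the relative dualizing sheaf of $p$ is $\cO_{\PP(V)}(1)|_X$, and its push-forward is $V$. Thus $p_*\cO_X=\cO$ and $R^1p_*\cO_X\cong V^*$, compatibly with base change. Consequently
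$$
h^1(X_t,\cO_{X_t})=h^0(\PP^1,V_t^*)\quad\mbox{and}\quad
h^0(X_t,\omega_{X_t})=h^0\bigl(\PP^1,V_t(-2)\bigr).
$$
These equal $3$ and $0$ for $t\neq 0$, but $a+2$ and $a-1$ for $t=0$. Since $X_0$ is integral, all its plurigenera are positive, while those of $C\times\PP^1$ vanish.
\end{exmp}

Finally, (\ref{main}.1) does not extend to total spaces with rational singularities.

\begin{exmp}\label{ex.flip}
Let $Z$ be the projective cone over $\PP^2\times\PP^3$, embedded by $\cO(1,2)$. It has dimension $6$, and it has two small modifications $Z^-\to Z\leftarrow Z^+$, with exceptional loci $\PP^2$ and $\PP^3$. Along $\PP^2$, the variety $Z^-$ has transversal singularity $\CC^4/\{\pm 1\}$. So it is $\QQ$-factorial, Gorenstein and terminal. The variety $Z^+$ is smooth, and the normal bundle of $\PP^3$ is $\cO(-2)^3$. Hence $K_{Z^+}$ is ample over $Z$.

Let $H$ be a sufficiently ample divisor on $Z$. Five general members of $|H|$ meet in a smooth curve that avoids the vertex. Blowing it up in $Z^\pm$, we get morphisms $g^\pm:X^\pm\to\PP^4$. Any four independent members of this linear system meet in a surface in $Z$, since a fifth one cuts their intersection down to a curve. Thus all fibers of $g^-$ have dimension $2$, and $g^-$ is flat. On the other hand, a fiber of $g^+$ contains $\PP^3$.

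Over $\PP^4$, the class $K_{X^+}$ is equivalent to the pull-back of the ample class $K_{Z^+}+4H$. As $X^+\subset Z^+\times\PP^4$, it is $g^+$-ample. Since $X^-$ and $X^+$ are isomorphic in codimension $1$,
$$
X^+=\Proj_{\PP^4}\textstyle\bigoplus_m g^-_*\omega^m_{X^-/\PP^4}.
$$
This is not flat over $\PP^4$, so $g^-_*\omega^m_{X^-/\PP^4}$ fails to be locally free for infinitely many $m$.
\end{exmp}

For fibers not covered by (\ref{main}.3), Paragraph~\ref{main.pf} identifies the image of $\alpha_s$ with $H^0(Y_s,F_s)$. This description uses the whole family, and I do not know the answer to the following.

\begin{ques}
In Theorem~\ref{main}, with $L=\cO_X$, does the image of $\alpha_s$ depend only on the scheme $X_s$?
\end{ques}

\subsection*{Summands of dualizing sheaves}{\ }
\medskip

The sheaf in Proposition~\ref{twist} is a summand of the push-forward of the dualizing sheaf of a cyclic cover of $Y$. This cover need not have rational singularities, so \cite[Thm.~1]{kk} does not apply to it. We observe instead that the hyperplane section argument of \cite[Par.~8]{kk} works for each flat summand separately.

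\begin{lem}\label{summand}
Let $S$ be a smooth variety and $h:Y\to S$ a projective morphism with fibers of dimension $\leq n$, where $Y$ is a scheme of pure dimension $\dim S+n$. Let $W$ be smooth, possibly disconnected, and $f:W\to Y$ a projective morphism that maps each component of $W$ generically finitely onto a component of $Y$. Let $F$ be a direct summand of $f_*\omega_W$ that is flat over $S$. Then the $R^ih_*F$ are locally free and commute with base change.
\end{lem}

\begin{proof}
Since $F$ is flat, base change follows once all the $R^ih_*F$ are locally free. We work in an affine neighborhood of a point $s$, which we shrink as needed, and use induction on $n$. The case $n=0$ is clear.

For $n\geq 1$, let $H\subset Y$ be a general, sufficiently ample divisor. It contains no associated point of $F\otimes\cO_{Y_s}$, so we have an exact sequence
$$
0\to F\to F(H)\to F_H\to 0
\eqno{(\ref{summand}.1)}
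$$
with $F_H$ flat over $S$. The divisor $H_W:=f^*H$ is smooth, and $H_W\to H\to S$ satisfies our assumptions for $n-1$. By Grauert--Riemenschneider vanishing, the terms of
$$
0\to\omega_W\to\omega_W(H_W)\to\omega_{H_W}\to 0
\eqno{(\ref{summand}.2)}
$$
have no higher direct images under $f$. Thus (\ref{summand}.1) is a direct summand of the push-forward of (\ref{summand}.2). In particular, the $R^ih_*F_H$ are locally free by induction.

Since $H$ is sufficiently ample, $R^ih_*F(H)=0$ for $i>0$, and $h_*F(H)$ is locally free. So $R^{i+1}h_*F\cong R^ih_*F_H$ is locally free for $i\geq 1$, and we are left with
$$
0\to h_*F\to h_*F(H)\to h_*F_H\stackrel{\partial}{\longrightarrow}R^1h_*F\to 0.
\eqno{(\ref{summand}.3)}
$$
Here $\partial$ is a direct summand of
$$
\partial_W:(h\circ f)_*\omega_{H_W}\to R^1(h\circ f)_*\omega_W.
$$

We use two facts about $\partial_W$. First, every component of $W$ dominates $S$, so the target of $\partial_W$ is torsion-free \cite[2.1]{hdi1}. Second, there is an open subset $S^\circ\subset S$, with complement of codimension $\geq 2$, over which $\partial_W$ factors as a split surjection and then a split injection. This is \cite[Thm.~6]{kk}, based on \cite{hdi2}.

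So over $S^\circ$ there is a map $\sigma_W$ with $\partial_W\sigma_W\partial_W=\partial_W$. Its component $\sigma:R^1h_*F\to h_*F_H$ satisfies $\partial\sigma\partial=\partial$. Hence $\sigma\partial$ is an idempotent with kernel $\ker\partial$ over $S^\circ$. Since $h_*F_H$ is locally free, this idempotent extends over $S$. We get a decomposition $h_*F_H=E_1\oplus E_2$, where $E_1=\ker\partial$ over $S^\circ$.

As $R^1h_*F$ is torsion-free, $\partial(E_1)=0$. So $E_2\to R^1h_*F$ is surjective and generically injective, hence an isomorphism. Thus $R^1h_*F$ is locally free. By (\ref{summand}.3), $h_*F$ is the kernel of a surjection $h_*F(H)\to E_1$ of locally free sheaves, so it is locally free too.
\end{proof}

\begin{say}[Proof of Proposition~\ref{twist}]\label{twist.pf}
The sheaf $\cO_Y(M)$ is CM by \cite[5.25]{km}, hence flat over $S$. By Lemma~\ref{summand}, it is enough to write it as a direct summand of some $f_*\omega_W$. This is a standard covering argument.

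Let $q:Y'\to Y$ be a log resolution of $(Y,\Gamma)$. Write $K_{Y'}+\Gamma'=q^*(K_Y+\Gamma)$, and set
$$
M':=\lceil q^*M-\Gamma'\rceil,\qquad \Theta:=M'-(q^*M-\Gamma').
$$
The coefficients of $\Gamma'$ are $<1$, so $M'\geq\lfloor q^*M\rfloor$. Also $q_*M'=\lceil M-\Gamma\rceil=M$. Together these give $q_*\cO_{Y'}(M')=\cO_Y(M)$.

The divisor $\Theta$ has simple normal crossing support and coefficients in $[0,1)$. For some $r\geq 2$ we have $r\Theta\sim r(M'-K_{Y'})$. Let $\pi:Y''\to Y'$ be the corresponding normalized cyclic cover. It has rational singularities, and $\cO_{Y'}(K_{Y'}-M')$ is a direct summand of $\pi_*\cO_{Y''}$ \cite[\S 3]{ev}. By duality, $\cO_{Y'}(M')$ is a direct summand of $\pi_*\omega_{Y''}$. So any projective resolution $W\to Y''$ works. \qed
\end{say}

\subsection*{Allowing some singularities on the total space}{\ }
\medskip

The smoothness of $X$ was used mainly through lower bounds for log discrepancies. Keeping track of these gives the following.

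\begin{thm}\label{sing}
Let $g:X\to S$ be a flat, projective morphism from a klt variety to a smooth variety of dimension $d$, and fix $s\in S$. Set $N:=mK_X+L$, where $m\geq 1$ and $L$ is a $g$-semiample Cartier divisor.
\begin{enumerate}
\item Assume that $X$ is $\QQ$-factorial, and $A_X(E)\geq d-1$ whenever the center of $E$ lies in $X_s$. Then $g_*\cO_X(N)$ is free near $s$.
\item Assume that $X$ is smooth at the generic points of $X_s$, and $A_X(E)\geq d+1$ whenever the center of $E$ is a nowhere dense subset of $X_s$. Then (\ref{main}.1--3) hold at $s$ for $g_*\cO_X(N)$ and its restriction map to $H^0\bigl(X_s,\cO_X(N)|_{X_s}\bigr)$.
\end{enumerate}
\end{thm}

The inequality in (\ref{sing}.1) holds if $\mld(x,X)\geq\dim X-1$ for all closed points $x$. In Example~\ref{ex.flip} we have $d=4$ and $A_{X^-}(E)\geq 2$ for all exceptional $E$, so $d-1$ cannot be replaced by $d-2$.

\begin{proof}
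For (\ref{sing}.1), run the MMP as in Paragraph~\ref{main.pf}. By Lemma~\ref{key}, every irreducible component of $Y_s\setminus U$ has codimension $>d-1$ in $Y$. Thus $h$ is equidimensional, hence flat, over a neighborhood of $s$. In case (\ref{gmm}.1) we conclude by Proposition~\ref{twist}. In case (\ref{gmm}.2) the sheaf is zero.

For (\ref{sing}.2), note that $A_X(E)\geq d$ for every $E$ with center in $X_s$. Assume first that $X$ is $\QQ$-factorial. By Lemma~\ref{key}, $Y_s\setminus U$ has codimension $>d$ in $Y$, and it has codimension $>d+1$ if $U_s$ is dense in $X_s$. As in Paragraph~\ref{fibers.pf}, it follows that $h$ is flat near $s$, and that (\ref{fibers}.2--3) hold for the fiber over $s$. The sheaf $\cO_X(N)|_{X_s}$ is CM by \cite[5.25]{km}, and $Y$ is smooth at the generic points of $Y_s$. So Paragraph~\ref{main.pf} applies without change.

In general, let $\mu:X'\to X$ be a small $\QQ$-factorialization \cite[1.4.3]{bchm}. It does not change log discrepancies, and it is an isomorphism over the smooth locus of $X$. An irreducible component $T\subset X'_s$ has codimension $\leq d$ in $X'$. By Theorem~\ref{landi}, it is the center of a divisor $E$ with $A_X(E)\leq d$. So $\mu(T)$ is an irreducible component of $X_s$. Thus $X'_s\to X_s$ restricts to an isomorphism between dense open subsets, and $X'\to S$ satisfies our assumptions near $s$.

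Let $N'$ be the birational transform of $N$. Then $\mu_*\cO_{X'}(N')=\cO_X(N)$, and the restriction map for $X'$ is the composite of $\alpha_s$ with the pull-back
$$
H^0\bigl(X_s,\cO_X(N)|_{X_s}\bigr)\to H^0\bigl(X'_s,\cO_{X'}(N')|_{X'_s}\bigr).
$$
The pull-back is injective, since $\cO_X(N)|_{X_s}$ has no embedded points. So the assertions for $X'$ imply those for $X$.
\end{proof}

\end{document}
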